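\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\W}{{\mathcal W}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[The Gronwall problem in higher dimension]
{\sc Linearizable $(n+1)$-webs and the Gronwall problem in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine in how many projectively different ways an irreducible
$(n+1)$-web of hypersurfaces in dimension $n\ge3$ can be linearized.
The uniqueness that Gronwall predicted in the plane fails in each of
these dimensions, but only for algebraic reasons: if there are two
classes of linearizations, then every linearization is dual to a curve
of degree $n+1$ with rational components. There are at most $n+2$
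classes, with equality exactly for the webs dual to smooth rational
curves of degree $n+1$. The only exception is the web dual to the
quartic $(1:t:t^3:t^4)$, which has seven.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GMS}, Grifone, Muzsnay and Saab reduced the linearization of a
non-parallelizable planar $3$-web to polynomial equations in one
unknown, and deduced that there are at most $15$ projective classes of
linearizations. Behind this bound lies a question of Gronwall
\cite{Gro}: does an equation between three variables determine its
alignment chart? The question makes sense for an equation between any
number $n+1$ of variables, that is, for an $(n+1)$-web of hypersurfaces
in dimension $n$. We know of no earlier general bound for $n\ge3$.

Here we give the sharp answer, in every dimension, for all equations
which do not split into two equations with fewer variables. Some such
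restriction is needed, since an equation which splits can have
infinitely many charts. We do not classify the charts of these
equations.

\section{Introduction to the Gronwall problem for $(n+1)$-webs}

An \emph{$(n+1)$-web} $\W$ on a domain $U\subset\C^n$, $n\ge2$, consists
of the foliations defined by holomorphic functions $u_0,\dots,u_n$, any
$n$ of which are local coordinates. A \emph{linearization} is a local
biholomorphism $U\to\PP^n$ which sends each leaf into a hyperplane. Two
linearizations belong to the same \emph{class} if they differ by a
projective transformation. The leaves of a linearized web trace $n+1$
arcs in the dual projective space. If these arcs lie on an algebraic
curve of degree $n+1$, the linearization is said to be \emph{dual} to
that curve.

The functions $u_i$ satisfy one equation. The web is
\emph{parallelizable} if they can be chosen so that it reads
$\sum u_i=0$. It is \emph{reducible} (cf.\ \cite{Gol}) if the equation
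can be written
\[
 F(u_i,\ i\in I)=G(u_j,\ j\in J),\qquad
 \{0,\dots,n\}=I\sqcup J,\quad |I|,|J|\ge2,
\]
and \emph{irreducible} otherwise. For $n\ge3$ an irreducible web is not
parallelizable. A polynomial is \emph{multi-affine} if it has degree at
most one in each variable.

The number $n+1$ is the critical one. With $n$ foliations the
linearizations depend on arbitrary functions, and with $n+2$ foliations
in general position there is at most one class \cite{Pi}. For $n=2$,
finite bounds go back to Bol and Bor\r{u}vka; see \cite{GMS,GL} for the
bound $15$ and \cite{Ag2} for the history. Uniqueness was proved by Wang
\cite{Wa} for non-parallelizable webs whose curvature vanishes to order
three at a point, and by Agafonov \cite{Ag1} for those with an
infinitesimal symmetry. For $n\ge3$ the closest earlier result comes
from matrix theory. Loewy's theorem on matrices with equal principal
minors \cite{Lo} controls the linearizations in which all the foliations
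are pencils, and we use it for that case.

Our proof has three steps. We show that the map between two
linearizations is algebraic, then bound the degree of the dual curve by
a monodromy argument, and finally count. Proving algebraicity first and
studying branching afterwards is also the plan of Hwang's work \cite{Hw}
on webs of curves. There the families of leaves are assumed algebraic,
whereas here they are only analytic. Our first step uses K\"ahler
differentials and their Lie derivatives in the manner of Ax \cite{Ax};
see \cite{BCFN,PT} for related transcendence theorems.

All statements are local, near a general point. The main result is the
following.

\begin{theorem}\label{main}
Let $\W$ be an irreducible $(n+1)$-web in dimension $n\ge3$.
\begin{enumerate}
\item If $\W$ has more than one class of linearizations, then every
linearization is dual to a curve of degree $n+1$ with rational
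components. In this case $\W$ has a multi-affine equation, unique up to
M\"obius transformations of the variables.
\item The $4$-web $\W_*$ with equation $\sum_{0\le i<j\le3}x_ix_j=0$,
which is dual to the quartic $(1:t:t^3:t^4)$, is irreducible and has
exactly $7$ classes of linearizations.
\item If $\W$ is not equivalent to $\W_*$, it has at most $n+2$ classes
of linearizations. It has exactly $n+2$ if and only if it is equivalent
to the web dual to a smooth rational curve of degree $n+1$ spanning
$\PP^n$.
\end{enumerate}
\end{theorem}

By complexification, the upper bounds hold for real analytic webs too.

\section{Notations and definitions}

Indices run through $\{0,\dots,n\}$. We choose multiples $\omega_i$ of
$du_i$ with $\sum\omega_i=0$, and write $u_I=(u_i)_{i\in I}$ and
$\omega_I=\sum_{i\in I}\omega_i$. A \emph{$K$-slice} is a submanifold
obtained by giving general constant values to the $u_l$ with
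$l\notin K$. It has dimension $|K|-1$, and every linearization maps it
into a linear subspace of that dimension.

\begin{lemma}\label{red}
The web is reducible if and only if $\omega_I$ is integrable for some
$I$ with $2\le|I|\le n-1$. The form $\omega_I$ is integrable as soon as
it is proportional to a form in the variables $u_I$ alone.
\end{lemma}

\begin{proof}
Let $J$ be the complement of $I$. The spans of $du_I$ and of $du_J$ meet
in the line generated by $\omega_I=-\omega_J$. Hence the functions both
of $u_I$ and of $u_J$ are the first integrals of $\omega_I$. If
$\omega_I$ is proportional to a form $\beta$ in the variables $u_I$, the
$I$-slices project onto integral hypersurfaces of $\beta$ which fill an
open set. So $\beta$ is integrable.
\end{proof}

In particular, irreducibility passes to open subsets. The same is true
of the inequivalence of two linearizations, so we shall shrink $U$
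freely.

We denote by $H_b$ the space of binary forms of degree $b$, written as
polynomials in $t$; the factor $t-\infty$ stands for $1$. Given values
$x_i$, we put $P_K=\prod_{i\in K}(t-x_i)$. Every symmetric multi-affine
polynomial in $x_K$ is $\psi(P_K)$ for a unique $\psi\in H_{|K|}^*$.

A form $g\in H_c$ is \emph{apolar} to $\psi\in H_b^*$ if
$\psi(gH_{b-c})=0$. We recall Sylvester's theorem \cite[\S1.3]{IK}. Let
$b\ge2$ and $\psi\ne0$, and let $r$ be the least degree of a nonzero
apolar form. Then $r\le b/2+1$, and the pairing $(g,h)\mapsto\psi(gh)$
on $H_c\times H_{b-c}$ has rank $\min(r,c+1,b-c+1)$. We have $r=1$
exactly when $\psi$ is a multiple of an evaluation, and then $\psi(P_K)$
is a product of linear factors. If $r=2$ and $b\ge3$, the apolar forms
of degree less than $b$ are the multiples of a single quadric $q_\psi$.

\section{The deformation tensor}

In this section $\W$ is an irreducible web whose leaves are pieces of
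hyperplanes of $\C^n$, and $\varphi:U\to\C^n$ is a second linearization.
Let $\nabla$ be the standard flat connection, and let
$\nabla'=\nabla+L$ be its pull-back by $\varphi$. The tensor $L$ is
symmetric. The map $\varphi$ is projective if and only if $L(v,v)$ is
proportional to $v$ for all $v$.

\begin{lemma}\label{tau}
Let $\omega$ define a foliation by hyperplanes which $\varphi$ sends into
hyperplanes. There are a $1$-form $\tau$ and a function $R$ such that
\[
 \omega(L(v,v))=2\,\omega(v)\,\tau(v),\qquad \tau\equiv dR\pmod\omega .
\]
\end{lemma}

\begin{proof}
The form $\omega$ is the product of a function $a$ and a covector which
is constant along each leaf. Hence
$\nabla_v\omega=d\log a(v)\,\omega$ whenever $\omega(v)=0$. The same
holds for $\nabla'$ with a function $a'$. Put $R=\log(a/a')$.
Subtracting, we get
\[
 \omega(L(v,w))=dR(v)\,\omega(w)+\omega(v)\,\mu(w)
\]
for some $1$-form $\mu$. The symmetry of $L$ gives
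$\mu\equiv dR\pmod\omega$, and we take $\tau=(dR+\mu)/2$.
\end{proof}

Let $\tau_i$ and $R_i$ correspond to $\omega_i$. Given a $1$-form
$\lambda$, define functions $s_{ij}$ by
\[
 \tau_i-\lambda=\sum_{j\ne i}s_{ij}\,\omega_j .
\]
Let $v_{ij}$ be the vector on which $\omega_i=1$, $\omega_j=-1$ and the
other forms vanish. The quadratic form $\sum\omega_i(\tau_i-\lambda)$ is
zero, and its value on $v_{ij}$ is $-s_{ij}-s_{ji}$. So the matrix
$(s_{ij})$ is skew-symmetric. It plays the role of the base $s$ of
\cite{GMS}. Let $\mathcal G_\lambda$ be the graph on $\{0,\dots,n\}$
whose edges are the pairs with $s_{ij}\not\equiv0$.

\begin{proposition}\label{block}
If $\lambda$ is closed and every connected component of
$\mathcal G_\lambda$ has at most $n-1$ vertices, then $\varphi$ is
projective.
\end{proposition}

\begin{proof}
Write $\lambda=d\rho$ and $\omega_k=h_k\,du_k$. Suppose that a component
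$I$ has at least two vertices. For $i\in I$, the form $d(R_i-\rho)$ is a
combination of the $\omega_k$ with $k\in I$. So $R_i-\rho$ is a function
of $u_I$, and the same is true of
\[
 s_{ik}h_k=\partial(R_i-\rho)/\partial u_k\qquad(k\in I,\ k\ne i).
\]
By skew-symmetry, $h_k/h_i$ is a function of $u_I$ for every edge $ik$
of $I$, and hence for all $i,k\in I$. By Lemma~\ref{red} the web is
reducible, a contradiction. Therefore the graph has no edges, and
$L(v,v)=2\lambda(v)v$.
\end{proof}

No general position is assumed in the next statement.

\begin{proposition}\label{extra}
Suppose that some open subset of $U$ carries a foliation by hyperplanes,
different from those of $\W$, whose leaves are sent into hyperplanes by
$\varphi$. Then $\varphi$ is projective.
\end{proposition}

\begin{proof}
Let $\omega=\sum c_i\omega_i$ define this foliation, and take for
$\lambda$ the form attached to $\omega$ by Lemma~\ref{tau}. Evaluating
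$\sum c_i\omega_i(\tau_i-\lambda)=0$ on $v_{ij}$ gives
\[
 (c_i-c_j)\,s_{ij}=0.
\]
Put $i$ and $j$ in the same block when $c_i\equiv c_j$. Each component
of $\mathcal G_\lambda$ lies in a block.

If there were only two blocks $I$ and $J$, then $\omega_I$ would be
proportional to $\omega$, hence integrable. As the foliation is new, we
would have $|I|,|J|\ge2$, contrary to irreducibility. So there are at
least three blocks, each with at most $n-1$ elements.

It remains to prove $d\lambda=0$, and it suffices to do so on every
$\{i,j,k\}$-slice. If $i,j,k$ lie in three different blocks, then
$L(v,w)=\lambda(v)w+\lambda(w)v$ on the slice. Taking the trace, we see
that $3\lambda$ is there the logarithmic differential of the Jacobian of
$\varphi$, considered as a map between two planes. Otherwise some block
contains none of $i,j,k$. For $l$ in that block,
$\lambda=\tau_l=dR_l$ on the slice. Proposition~\ref{block} now applies.
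\end{proof}

\section{The first obstruction}

The first constraint on a second linearization is that it must be
algebraic. This holds for algebraic leaves of any degree.

\begin{theorem}\label{alg}
Let $\W$ be a non-parallelizable $(n+1)$-web on $U\subset\C^n$, $n\ge2$,
and let $\varphi:U\to\C^n$ be a local biholomorphism. Suppose that every
leaf of $\W$ lies in an algebraic hypersurface, and that so does its
image. Then the components of $\varphi$ are algebraic functions.
\end{theorem}

\begin{proof}
Let $M$ be the field of meromorphic functions on $U$, and $M_i$ the
subfield of functions of $u_i$. Let $\Omega=\Omega_{M/\C}$ be the space
of K\"ahler differentials of the abstract field $M$, with universal
derivation $\delta$. Elements of $M$ are algebraically independent if
and only if their images under $\delta$ are linearly independent. In
particular, linear independence in $\Omega$ is preserved when $U$ is
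shrunk. Let $\pi(a\,\delta b)=a\,db$ be the map from $\Omega$ to
meromorphic $1$-forms.

Let $\Omega_i$ be the $M$-span of $\delta M_i$. Functions of different
coordinates are algebraically independent of one another, so
\begin{equation}\label{indep}
 \text{the sum of any $n$ of the spaces $\Omega_i$ is direct.}
\end{equation}
The space $N_i=\Omega_i\cap\ker\pi$ is spanned by the elements
$\nu(h)=\delta h-h'\,\delta u_i$, where $h\in M_i$ and $h'=dh/du_i$. We
fix a basis of $N_i$ made of such elements. A vector field $X$ acts on
$\Omega$ by $\mathcal L_X(a\,\delta b)=X(a)\,\delta b+a\,\delta(Xb)$,
and a direct computation gives
\begin{equation}\label{lie}
 \mathcal L_X\nu(h)=X(u_i)\,\nu(h')\qquad(h\in M_i).
\end{equation}
Thus $\mathcal L_X$ preserves $N_i$, and on $N_i$ it is $M$-linear in
$X$. We assume that $\varphi$ is not algebraic, and prove that $\W$ is
parallelizable.

\smallskip
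\emph{Step 1: the sum of all the $N_i$ is not direct.}
Let $z_1,\dots,z_n$ be the coordinates of $\C^n$. Define $M$-linear
sections of $\pi$ by $\sigma(dz_k)=\delta z_k$ and
$\sigma'(d\varphi_k)=\delta\varphi_k$.

For some $e$, the monomials in $z$ of degree at most $e$ are linearly
dependent on uncountably many leaves $u_i=\mathrm{const}$. The maximal
minors of the matrix of their Taylor coefficients along the leaves are
holomorphic in $u_i$, so they vanish identically. Hence $F(z)=0$ for a
nonzero polynomial $F$ with coefficients in $M_i$. If $F$ has least
degree, its partial derivatives $F_k(z)$ are not all zero. Applying
$\delta$ gives $\sum F_k(z)\,\delta z_k\in\Omega_i$, and therefore
$\sigma(\omega_i)\in\Omega_i$. In the same way
$\sigma'(\omega_i)\in\Omega_i$.

The elements $\sigma(\omega_i)-\sigma'(\omega_i)\in N_i$ have sum zero.
If they all vanished, each $\delta\varphi_k$ would be a combination of
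the $\delta z_l$, and $\varphi$ would be algebraic.

\smallskip
\emph{Step 2: there is a relation $\sum\eta_i=0$ with
$0\ne\eta_i\in\Omega_{M_i/\C}$ and $\pi(\eta_i)=0$.}
Let $\mathcal R\subset\bigoplus N_i$ be the space of families with sum
zero. It is nonzero, and by \eqref{indep} it projects injectively to
each $N_i$. Take $u_0,\dots,u_{n-1}$ as coordinates. The commuting
operators $D_k=\mathcal L_{\partial/\partial u_k}$ act on $\mathcal R$.

Choose $b\in\mathcal R\setminus\{0\}$ whose component $b_0$ involves as
few basis elements as possible, one of them with coefficient $1$. By
\eqref{lie} and minimality, $D_kb=0$ for $k\ge1$. Again by \eqref{lie},
all the $D_0^mb_1$ lie in the span of the finitely many basis elements
which occur in $b_1$. So the $D_0^mb$ span a finite-dimensional subspace
of $\mathcal R$, on which the $D_k$ define a flat meromorphic
connection.

After shrinking $U$, this connection has a nonzero horizontal section
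$(\eta_i)$. Applying to $\eta_i$ the vector fields which annihilate
$u_i$, we find that its coefficients belong to $M_i$.

\smallskip
\emph{Step 3: the $\eta_i$ are closed.}
We have $\delta\eta_i\in\Lambda^2\Omega_i$ and $\sum\delta\eta_i=0$. By
\eqref{indep}, any linear form on $\Omega_1$ extends to a linear form on
$\Omega$ which vanishes on $\Omega_2,\dots,\Omega_n$. Its contraction
with $\delta\eta_1$ then lies in $\Omega_0\cap\Omega_1=0$. Thus
$\delta\eta_1=0$, and likewise for the other indices.

\smallskip
\emph{Step 4: conclusion.}
Choose smooth affine varieties $V_i$ and $Y$ with $\C[V_i]\subset M_i$
and $\C[V_i]\subset\C[Y]\subset M$, such that $\eta_i$ is a regular form
on $V_i$. This form is not exact: $\eta_i=\delta h$ would give $dh=0$,
and then $\eta_i=0$. By the algebraic de Rham theorem \cite{Gr}, its
class in $H^1(V_i,\C)$ is nonzero. Hence the map
$\bigoplus H^1(V_i,\C)\to H^1(Y,\C)$ is not injective.

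Every smooth connected variety $V$ has a universal morphism to a
semi-abelian variety $\Alb V$. Its image generates $\Alb V$, and it
induces an isomorphism on $H^1(\,\cdot\,,\C)$ \cite{Ii,Fu}. A surjective
homomorphism of semi-abelian varieties is injective on $H^1$. So
$\Alb Y\to\prod\Alb V_i$ has a nonzero cokernel $G$. We obtain morphisms
$g_i:V_i\to G$, not all constant, whose sum is constant on $Y$.

After shrinking $U$, the inclusions of rings give holomorphic maps
$U\to Y\to V_i$ with Zariski dense images. Thus the $g_i$ define maps
$U\to G$, depending only on $u_i$ and not all constant, with constant
sum. Taking a coordinate of a local logarithm of $G$, we get a relation
$\sum h_i(u_i)=0$ in which some $h_i$ is nonconstant. Any $n$ of the
$du_i$ are independent, so all the $h_i$ are nonconstant, and $\W$ is
parallelizable.
\end{proof}

\section{Second obstruction}

The second constraint bears on the dual arcs. For $p\in\PP^n$ we write
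$p^\perp$ for the corresponding hyperplane of the dual space.

\begin{proposition}\label{degree}
Let $\W$ be irreducible and non-parallelizable, with $n\ge2$. If $\W$
has more than one class of linearizations, then every linearization is
dual to a curve of degree $n+1$.
\end{proposition}

\begin{proof}
We may assume that the given linearization is the identity. Let
$\varphi$ be a non-projective linearization. It is algebraic by
Theorem~\ref{alg}. Let $C_i$ be the Zariski closure of the $i$-th dual
arc, and let $\gamma_i(p)\in C_i\cap p^\perp$ be the $i$-th leaf through
$p$. The arc is transversal to $p^\perp$ at $\gamma_i(p)$, because it
defines a foliation near $p$. We choose $p$ so that $\gamma_i(p)$ is a
smooth point of $C_i$.

Write the hyperplanes $H$ near $\gamma_i(p)$ as graphs over
$\gamma_i(p)$. The image of $H$ lies in a hyperplane if and only if
$1,\varphi_1,\dots,\varphi_n$ are linearly dependent on $H$. This is
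expressed by the vanishing of minors of their Taylor coefficients at the
point above $p$. These minors are holomorphic algebraic functions of
$H$, and they vanish on the arc. They therefore vanish on the germ of
$C_i$. Indeed, a nonzero algebraic function on this germ satisfies a
polynomial equation whose constant term is a nonzero regular function on
$C_i$, and this term cannot vanish on a Zariski dense arc. So $\varphi$
sends every $H\in C_i$ near $\gamma_i(p)$ into a hyperplane $H'$, which
depends algebraically on $H$.

Suppose that $\dim C_i\ge2$. Choose a point of $C_i\cap p^\perp$ close
to $\gamma_i(p)$ but different from it, and an arc of $C_i$ through this
point transversal to $p^\perp$. This arc defines a new foliation near
$p$, contrary to Proposition~\ref{extra}. Hence $C=\bigcup C_i$ is a
curve. Let $\Gamma_i\to C_i$ be the finite covering on which the
algebraic function $H\mapsto H'$ is single-valued.

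Suppose that $\deg C>n+1$. For general $p$, some $C_i$ then meets
$p^\perp$ in a point $\tilde\gamma(p)$ different from all the
$\gamma_j(p)$. Let $X\subset\PP^n$ be the set of points $q$ such that
$q^\perp$ meets $C$ transversally at smooth points and avoids the branch
values of all the coverings $\Gamma_j\to C_j$.

The curve $C_i$ is not a line, so its dual variety is a hypersurface. By
biduality, a general hyperplane tangent to $C_i$ is simply tangent at
one point, is transversal to $C$ elsewhere, and avoids any given finite
set. A small loop in $X$ around this hypersurface therefore exchanges
two points of $C_i\cap q^\perp$. It fixes the other points of
$C\cap q^\perp$, and all the points of the $\Gamma_j$ above them. The
monodromy group of $C_i\cap q^\perp$ is the full symmetric group
\cite[Ch.~III, \S1]{ACGH}. So a conjugate of this loop, based at $p$,
exchanges $\gamma_i(p)$ and $\tilde\gamma(p)$, and fixes the germs
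$\gamma_j(p)'$ for all $j\ne i$.

Now $\varphi(p)=\bigcap_{j\ne i}\gamma_j(p)'$, so continuation along
this loop does not change the germ of $\varphi$. Continuing the identity
$\varphi(p)\in\gamma_i(p)'$, we find that $\varphi(p)$ lies in a
hyperplane which depends only on $\tilde\gamma(p)$. The foliation
defined by $\tilde\gamma$ contradicts Proposition~\ref{extra}.
\end{proof}

\noindent{\sc Remark.} For $n=2$ irreducibility is automatic, and a web
dual to a cubic is parallelizable \cite{BB}. So in the plane the
proposition gives the uniqueness predicted by Gronwall. For $n\ge3$ many
curves of degree $n+1$ define non-parallelizable webs, and these remain
to be studied.

\medskip
From now on $n\ge3$, and $\W$ is irreducible with more than one class of
linearizations. Consider one linearization. Each component of its dual
curve carries the arcs of a set $B$ of indices, and has degree $|B|$. We
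call these sets the \emph{parts} of the linearization.

The components are rational. If $|B|\le n$, a general hyperplane section
of the component consists of $|B|$ independent points, so the component
is a rational normal curve. If $|B|=n+1$, its geometric genus is at most
$1$, and genus $1$ would make $\W$ parallelizable by Abel's theorem.

Choose a rational parameter $t$ on each component, and let $x_i$ be the
parameter of the $i$-th leaf. The parametrization of the component is
then a linear map $\gamma_B:\C^{n+1}\to H_{|B|}$ such that
\begin{equation}\label{gammaB}
 \gamma_B(p)=\xi_B(p)\prod_{i\in B}\bigl(t-x_i(p)\bigr),
\end{equation}
where $\xi_B$ is a nonzero linear form.

\begin{lemma}\label{det}
Let $|K|\ge3$, and let $K_1,\dots,K_m$ be the nonempty intersections of
$K$ with the parts. Each $K$-slice has an irreducible multi-affine
equation
\[
 \det\bigl(\rho_1(P_{K_1}),\dots,\rho_m(P_{K_m})\bigr)=0,
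\]
where the maps $\rho_a:H_{|K_a|}\to\C^m$ are linear.

If $K=\{i,j,k,l\}$ and $K_1=\{i,j\}$, then for some
$(x_k,x_l)\in\PP^1\times\PP^1$ this determinant vanishes identically in
$x_i,x_j$.
\end{lemma}

\begin{proof}
The slice is open in $\PP(E)$ for a subspace $E$ of dimension $|K|$. On
$E$ the form $\gamma_B(p)$ is divisible by $P_{B\setminus K}$. The
quotients define a map $E\to\bigoplus H_{|K_a|}$, which is injective
because the leaves have no common point. Its cokernel has dimension $m$,
and we let the $\rho_a$ be the maps to this cokernel.

When the $x_i$ in each part are distinct, the determinant vanishes
exactly when the hyperplanes with parameters $x_i$, $i\in K$, have a
common point in $\PP(E)$. So it is a nonzero multi-affine polynomial
which vanishes on the slice. Any $|K|-1$ of the $x_i$ are coordinates on
the slice. Hence the irreducible factor which vanishes there involves
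every variable, and is the whole polynomial.

For the last assertion, either $m=2$ and $\rho_2:H_2\to\C^2$ has a
kernel, or $m=3$ and $\rho_2\oplus\rho_3:H_1\oplus H_1\to\C^3$ has a
kernel. Such a kernel provides the required values.
\end{proof}

In particular, $\W$ itself has a multi-affine equation
$f(x_0,\dots,x_n)=0$, and the equations of the slices are the
restrictions of $f$, up to constant factors. The next lemma completes
the proof of Theorem~\ref{main}\,(1).

\begin{lemma}\label{mobius}
If first integrals $x_i$ and $y_i=h_i(x_i)$ both give multi-affine
equations of $\W$, then the $h_i$ are M\"obius transformations.
\end{lemma}

\begin{proof}
Write the Schwarzian of $h_i$ as
$\{h_i,x_i\}\,dx_i^2=\kappa_i\,\omega_i^2$. On an $\{i,j\}$-slice, $x_j$
is a M\"obius function of $x_i$, and $y_j$ is one of $y_i$. So the two
Schwarzians agree there. Since $\omega_i=-\omega_j$ on the slice, all
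the $\kappa_i$ equal one function $\kappa$. If $\kappa\not\equiv0$, the
forms $\sqrt\kappa\,\omega_i$ are closed and have sum zero, and $\W$ is
parallelizable.
\end{proof}

\section{The linearization theorem}

Let $\Phi_I$ be the span of the polynomials in $x_I$ obtained from $f$
by giving values to the other variables.

\begin{lemma}\label{flat}
The web defined by an irreducible multi-affine polynomial involving all
the variables is irreducible if and only if $\dim\Phi_I\ge3$ whenever
$2\le|I|\le n-1$.
\end{lemma}

\begin{proof}
Since $f$ is irreducible, $\dim\Phi_I\ge2$. If equality holds, then
$f=a(x_I)c(x_J)+b(x_I)d(x_J)$, and the equation reads $a/b=-d/c$.
Conversely, suppose that the equation can be written $F(x_I)=G(x_J)$.
Up to a factor, the equation $f(\,\cdot\,,x_J)$ of an $I$-slice then
depends only on $G(x_J)$. So it describes an irreducible curve spanning
$\PP(\Phi_I)$. Varying a single $x_j$ shows that this curve is a line.
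\end{proof}

Call $i$ and $j$ \emph{twins} if $f$ becomes symmetric in $x_i,x_j$
after a M\"obius change of $x_j$. Then $\Phi_{\{i,j\}}$ is spanned by
$1$, $x_i+x_j$ and $x_ix_j$. Its decomposable elements are the multiples
of the products $(x_i-a)(x_j-a)$, so the M\"obius change is unique.

Being twins is an equivalence relation. We choose the coordinates so
that $f$ is symmetric in each class of twins. By Lemmas~\ref{det}
and~\ref{mobius}, every part of every linearization lies in a class of
twins, and we may use these same coordinates in \eqref{gammaB}.

\begin{proposition}\label{parts}
\textup{(a)} Two linearizations with a common part $B$, $|B|\ge2$,
belong to the same class.

\textup{(b)} There are at most two classes all of whose parts are
singletons.
\end{proposition}

\begin{proof}
(a) Use the affine chart $\xi_B=1$ for each of the two linearizations.
By \eqref{gammaB}, the coefficients of $P_B$ are affine functions for
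both, so their differentials annihilate $L$. These differentials span
the $\omega_i$ with $i\in B$. Hence $\tau_i=0$ for $i\in B$, and the
elements of $B$ are isolated vertices of $\mathcal G_0$.
Proposition~\ref{block} applies.

(b) For this proof, change the coordinates so that $x_0\cdots x_n$ has
coefficient $1$ in $f$. In a linearization by pencils, the hyperplanes
$x_i=\infty$ then have no common point. Taking them as coordinate
hyperplanes, we get
\begin{equation}\label{pencils}
 x_i=(Ap)_i/p_i,\qquad f=\det(\diag(x)-A)
\end{equation}
for a matrix $A$ of size $n+1$. Its principal minors are determined by
$f$.

Loewy's theorem \cite{Lo} concerns a matrix $A$ of size at least $4$
which no permutation of the indices makes block triangular. Suppose that
for every partition $I\sqcup J$ with $|I|,|J|\ge2$, one of the blocks
$A_{IJ}$, $A_{JI}$ has rank at least $2$. The theorem states that every
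matrix with the same principal minors is conjugate to $A$ or to $A^T$ by
a diagonal matrix.

The first hypothesis holds because $f$ is irreducible. The second holds
because two blocks of rank at most $1$ would give $\dim\Phi_I\le2$.
Diagonally conjugate matrices give equivalent linearizations, which
proves (b).
\end{proof}

We must now find how a class of twins can be divided into parts.

\begin{lemma}\label{two}
Suppose that a class of twins $B$ is the union of two parts of some
linearization, each with at least two elements. Then $|B|=4$, and no
linearization has a part of three elements contained in $B$.
\end{lemma}

\begin{proof}
Put $b=|B|$ and write $f=\psi(P_B)$, where $\psi\in H_b^*$ is
multi-affine in the other variables. Apply Lemma~\ref{det} to $K=B$. The
pairing defined by $\psi$ between the two parts has rank at most $2$,
and $\psi$ is not an evaluation. So $\psi$ has an apolar quadric
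$q_\psi$.

If $q_\psi$ were constant up to a factor, $f$ would vanish identically
when $x_i,x_j$ are its roots, for $i,j\in B$. This would give
$\dim\Phi_{\{i,j\}}\le2$. So $q_\psi$ varies with some $x_l$,
$l\notin B$. Fix the remaining variables, and write
$\psi=\psi_0+x_l\psi_1$. A form of degree less than $b$ which is apolar
to both $\psi_0$ and $\psi_1$ is divisible by infinitely many
non-proportional quadrics, and is therefore zero.

The product of two of these quadrics is apolar to $\psi_0$ and
$\psi_1$. Hence $b=4$. If some linearization had a part $K_1\subset B$
with three elements, Lemma~\ref{det} would apply to $K=B\cup\{l\}$ with
$m=3$. A nonzero cubic in the kernel of $\rho_1:H_3\to\C^3$ would then
be apolar to $\psi_0$ and $\psi_1$, a contradiction.
\end{proof}

For $\psi\in H_b^*$, consider the form $\hat\psi(a)=\psi((t-a)^b)$. The
evaluations correspond to $b$-th powers, and for $b=3$ they form a
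twisted cubic in $\PP(H_3^*)$. Two kinds of lines in this space will
occur. A \emph{chord} consists of the $\psi$ apolar to a given quadric.
An \emph{axis} consists of the $\psi$ such that $\hat\psi$ has two given
distinct roots. Every chord meets the twisted cubic, and no axis does. A
point off the cubic lies on exactly one chord, and a plane contains at
most three chords.

\begin{lemma}\label{three}
Suppose that three twins lie in three different parts of some
linearization. Then either $\W$ is equivalent to $\W_*$, or all parts of
all linearizations are singletons.
\end{lemma}

\begin{proof}
Let $T=\{i,j,k\}$ be these twins and $J$ the complement of $T$. Write
$f=\psi(P_T)$, where $\psi\in H_3^*$ is multi-affine in $x_J$. When one
variable $x_l$, $l\in J$, moves, $\psi$ describes a line
$\Lambda_l\subset\PP(H_3^*)$.

\smallskip
\emph{Each $\Lambda_l$ is a chord or an axis.}
Apply Lemma~\ref{det} to $K=T\cup\{l\}$. Suppose first that $l$ lies in
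the part of an element of $T$. The equation of the slice is then
symmetric in four variables, and the last assertion of that lemma gives
a quadric apolar to all of $\Lambda_l$. So $\Lambda_l$ is a chord.

Otherwise the equation is $\det(v_i,v_j,v_k,v_l)$, where
$v_a=v_a^0+x_av_a^1$. By the Pl\"ucker relation, its determinant as a
bilinear form in $(1,x_i)$ and $(1,x_j)$ is
\[
 \pm\det(v_i^0,v_i^1,v_k,v_l)\,\det(v_j^0,v_j^1,v_k,v_l).
\]
(This is the familiar factorization of the Rayleigh difference of a
determinantal polynomial, cf.\ \cite{AV}.) Both factors are multi-affine
in $x_k,x_l$, and Lemma~\ref{app} of the Appendix gives the assertion.

\smallskip
\emph{The case $n=3$.}
Here $J=\{l\}$. A chord would give $\dim\Phi_{\{i,j\}}\le2$, so
$\Lambda_l$ is an axis. Move its two roots to $0$ and $\infty$. After a
change of $x_l$ we get
$f=x_ix_j+x_ix_k+x_jx_k+x_l(x_i+x_j+x_k)$, the equation of $\W_*$.

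\smallskip
\emph{The case $n\ge4$.}
The lines $\Lambda_l$ through a general value of $\psi$ do not all
coincide. Otherwise $\omega_J$ would be proportional to a form in $x_J$,
contrary to Lemma~\ref{red}. In particular they are not all chords.

Suppose that $\Lambda_l$ is a chord and $\Lambda_m$ an axis. When $x_l$
and $x_m$ vary, $\psi$ sweeps out a plane or a smooth quadric. This
surface contains infinitely many chords, so it is a quadric, ruled by
the $\Lambda_l$ and by the $\Lambda_m$. The chords of a ruling are
disjoint, so the quadric contains the twisted cubic. The cubic then
meets the lines of both rulings, which is impossible for an axis.

Hence all the $\Lambda_l$ are axes. So each $x_l$ moves exactly one of
the three roots $y_1,y_2,y_3$ of $\hat\psi$. If $J_a$ is the set of
indices which move $y_a$, then $\omega_{J_a}$ is proportional to $dy_a$,
and irreducibility forces $|J_a|\le1$. Each root is thus constant or a
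M\"obius function of one variable. After M\"obius changes in $x_J$,
\[
 f=\bigl\langle P_T,\ (t-y_1)(t-y_2)(t-y_3)\bigr\rangle ,
\]
where $\langle\,,\rangle$ is the invariant pairing on $H_3$. Here
$y_1=x_l$ and $y_2=x_m$ for any two chosen indices $l,m\in J$, and $y_3$
is a third variable or a constant.

The index $l$ is not a twin of $T$. If it were, the equation of the
$(T\cup\{l\})$-slice would be given by some $\chi\in H_4^*$ depending
affinely on $x_m$. The fixed roots $y_2,y_3$ of the axis $\Lambda_l$
would be double roots of $\hat\chi$. But a pencil of binary forms has no
moving double root. So every part of every linearization lies in $T$ or
in $J$.

Finally, the orthogonal of $(t-y_3)H_2$ is spanned by $(t-y_3)^3$, which
is not in $(t-x_k)H_2$. So the equation of an $\{i,j,l,m\}$-slice is a
nondegenerate pairing of $P_{\{i,j\}}$ with $P_{\{l,m\}}$. By the last
assertion of Lemma~\ref{det}, neither $\{i,j\}$ nor $\{l,m\}$ lies in a
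part. These pairs are arbitrary in $T$ and in $J$, so all parts are
singletons.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(2) and (3)]
Suppose that $\W$ is not equivalent to $\W_*$ and has more than two
classes of linearizations. If no class of twins has more than two
elements, Proposition~\ref{parts} gives at most $2+(n+1)/2<n+2$ classes.

Otherwise let $B$ be a class of twins with $|B|\ge3$. By
Lemma~\ref{three} and Proposition~\ref{parts}\,(b), every linearization
divides $B$ into at most two parts. In the situation of Lemma~\ref{two},
$B$ is always one part or a union of two pairs, so there are at most $4$
classes by Proposition~\ref{parts}\,(a). In the remaining case, every
linearization has $B$ or some $B\setminus\{i\}$ as a part. Then there
are at most $|B|+1\le n+2$ classes. The number $n+2$ can thus be reached
only if $f$ is symmetric in all the variables.

Now let $f=\psi(P)$ be symmetric, with $P=\prod_{i=0}^n(t-x_i)$. By
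Lemma~\ref{flat} and Sylvester's theorem, $f$ defines an irreducible web
if and only if $\psi$ has no apolar quadric. This means that the linear
system $\ker\psi\subset H_{n+1}$ embeds $\PP^1$ as a smooth curve of
degree $n+1$ spanning $\PP^n$. Every such curve arises in this way.

The map $x\mapsto[P]\in\PP(\ker\psi)$ is a linearization, dual to this
curve. For each $i$, the map
\[
 x\longmapsto [Q]\in\PP(H_n),\qquad Q=P/(t-x_i),
\]
is another one. Indeed, the leaves are the hyperplanes $Q(x_j)=0$ for
$j\ne i$, and $\psi(tQ)=x_i\,\psi(Q)$. These $n+2$ linearizations have
different parts, so they are inequivalent. This proves (3).

The web $\W_*$ is the case where $n=3$ and $\psi$ is the coefficient of
$t^2$, which has no apolar quadric. By Lemma~\ref{det}, no part has
exactly two elements. So besides the five classes just found there are
at most two, given by pencils.

To construct them we use the representation of the matroid $U_{2,4}$ by
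sixth roots of unity (cf.\ \cite{COSW}). Let $\zeta=e^{\pi\sqrt{-1}/3}$,
and let $w_0,\dots,w_3$ be the vectors $(1,0)$, $(0,1)$, $(1,1)$,
$(1,\zeta)$. All their $2\times2$ minors have modulus $1$, so
$\det(\sum x_iw_i\bar w_i^T)=\sum_{i<j}x_ix_j$. On the projectivization
of
\[
 \Bigl\{(y,z)\in\C^4\times\C^2:\ \sum y_iw_i=0\Bigr\},
\]
the pencils $x_i=y_i/(\bar w_i^Tz)$ therefore linearize $\W_*$. Replacing
$\zeta$ by $\bar\zeta$ gives a second linearization. The four planes
$x_i=\infty$ belong to one pencil. Their cross-ratios in the two
linearizations are non-real and conjugate, so the two classes are
different. This proves (2).
\end{proof}

\noindent{\bf Examples}

\begin{enumerate}
\item Let $A$ be a general matrix of size $n+1\ge4$, and consider the
web \eqref{pencils}. For $2\le|I|\le n-1$ we have $\dim\Phi_I\ge4$. By
semicontinuity it suffices to check this for one matrix, and we take one
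for which $f$ is $(x_ix_j-1)(x_kx_l-1)$ times the other variables, with
$i,k\in I$ and $j,l\notin I$. So the web is irreducible and has no
twins. It has exactly two classes of linearizations, given by $A$ and
$A^T$, since these matrices are not diagonally conjugate.

\smallskip
\item Irreducibility cannot be replaced by non-parallelizability. Let
$u_0(x,y)$, $u_1(x,y)$ and $x$ define any non-parallelizable linear
$3$-web in the plane. On $\C^3$ put $u_2=z$ and $u_3=x-z$. The $4$-web
$(u_0,\dots,u_3)$ is reducible and not parallelizable, and two of its
dual arcs may be transcendental. The maps
\[
 (x,y,z)\longmapsto\bigl(x,\ y,\ z(x-z)+cz\bigr),\qquad c\in\C,
\]
give infinitely many classes of linearizations.
\end{enumerate}

\section{Appendix}

\begin{lemma}\label{app}
Let $\psi_y=\psi_0+y\psi_1$ describe a line $\Lambda$ in $\PP(H_3^*)$.
Suppose that the determinant of the bilinear form
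$(g,h)\mapsto\psi_y((t-x)gh)$ on $H_1$ is a product of two multi-affine
polynomials in $x,y$. Then $\Lambda$ is a chord or an axis.
\end{lemma}

\begin{proof}
Put $\mu_m=\psi_y(t^m)=a_m+yb_m$. The determinant in question is
\[
 \begin{vmatrix}1&x&x^2\\ \mu_0&\mu_1&\mu_2\\ \mu_1&\mu_2&\mu_3\end{vmatrix}.
\]
For general $y$ this is the apolar quadric of $\psi_y$, in the variable
$x$. By hypothesis, each of its roots is constant or a M\"obius function
of $y$.

If a root $a$ is constant, the functionals
$\psi_y((t-a)\,\cdot\,)\in H_2^*$ are all multiples of evaluations. A
smooth conic contains no line, so they are multiples of the evaluation
at a single point $a'$. Then $\Lambda$ is the chord defined by
$(t-a)(t-a')$.

Otherwise, after M\"obius changes of $y$ and $t$, the roots are either
$y$ and $cy$ with $c\ne0$, or $y-1$ and $y+1$. In the first case
apolarity reads
\[
 a_{m+2}+y\bigl(b_{m+2}-(1+c)a_{m+1}\bigr)
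 +y^2\bigl(ca_m-(1+c)b_{m+1}\bigr)+y^3cb_m=0
\]
for $m=0,1$. This gives $a_2=a_3=b_0=b_1=0$, and then $a_0=b_3=0$. So
$\psi_y(1)=\psi_y(t^3)=0$, and $\Lambda$ is an axis. In the second case
it reads
\[
 (a_{m+2}-a_m)+y(b_{m+2}-b_m-2a_{m+1})+y^2(a_m-2b_{m+1})+y^3b_m=0 .
\]
This gives $b_0=b_1=a_0=0$, $a_1=2b_2$ and $b_2=2a_1$. Hence
$a_1=b_2=0$, and then $a_2=a_3=b_3=0$. So $\psi_y=0$, and this case does
not occur.
\end{proof}

\end{document}
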